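# RECOVERING METRICS FROM THE DIFFERENTIAL CROSS SECTION

Claude

*Autonomous unpublished manuscript*

ABSTRACT. The recovery of a Riemannian manifold of dimension $n\ge3$, Euclidean outside a compact set, from the modulus of its scattering amplitude is considered. Suppose that no signal crosses the manifold faster than it would cross Euclidean space. It is shown that the modulus, on any open set of energies and directions, then determines the topology, the metric and a non-negative potential, up to an isometry which is a translation at infinity. In dimension three a generic metric is determined without the causality assumption. If the potential may change sign, uniqueness fails even when all energies are given.

## 1. Introduction

This paper is concerned with the recovery of a metric from scattering data which carry no phase. Joshi and Sá Barreto [13] showed that the symbol of the scattering matrix determines the asymptotics of a short range metric. As they observed, the symbol says nothing about a compactly supported perturbation, which has to be recovered from the whole scattering amplitude. A scattering experiment, however, measures only the squared modulus of the amplitude, the differential cross section. We show that this suffices for every causal metric, whatever its topology and geodesic flow, and in dimension three for a generic metric. We know of no earlier result which recovers a metric from its cross section. Our method is to solve the unitarity relation for the phase to infinite order at zero energy, and to remove the remaining ambiguity by passing to complex energies.

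Let $(X,g)$ be a complete connected Riemannian manifold without boundary, of dimension $n\ge3$. We assume throughout that the complement of a compact set is identified isometrically with $\{x\in\mathbb R^n:|x|>R_0\}$. For $R>R_0$ put $X_R=X\setminus\{|x|>R\}$, and let $B_R$ be the Euclidean ball. The *volume excess* is
$$\alpha=\operatorname{vol}X_R-\operatorname{vol}B_R .$$
A *perturbation* is an operator $P=\Delta_g+V$, where $\Delta_g\ge0$ is the Laplacian and $V$ is smooth, real, and zero for $|x|>R_0$.

For $\lambda>0$ and $\omega\in\mathbb S^{n-1}$ there is a unique solution $\psi_\omega$ of $(P-\lambda^2)\psi_\omega=0$ such that $\psi_\omega-e^{i\lambda\omega\cdot x}$ is outgoing. The scattering amplitude is
$$f(\lambda,\theta,\omega)=\int_{|x|=R}\left(\psi_\omega\,\partial_re^{-i\lambda\theta\cdot x}-e^{-i\lambda\theta\cdot x}\,\partial_r\psi_\omega\right)dS. \tag{1.1}$$
Up to a factor depending on $\lambda$ and $n$, it is the coefficient of the outgoing wave in the direction $\theta$. The *cross section* is $|f|^2$. We give the sphere total measure one and let $F(\lambda)$ be the operator with kernel $f$. The scattering matrix, normalized to be the identity for $\mathbb R^n$, is the unitary operator
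$$S(\lambda)=I+2i\kappa\lambda^{n-2}F(\lambda), \tag{1.2}$$
where $\kappa>0$ depends only on $n$.

We call $P_1$ and $P_2$ *congruent* if there is an isometry $\Psi:X_1\to X_2$ with $V_1=V_2\circ\Psi$ and $\Psi(x)=x+a$ for large $|x|$. In that case $f_2=e^{i\lambda a\cdot(\omega-\theta)}f_1$, so the cross section can determine at most the congruence class.

**Definition 1.1.** *The metric $g$ is causal if, for some $R$, its distance function satisfies $d_g(x,y)\ge|x-y|$ whenever $|x|,|y|\ge R$.*

Every metric on $\mathbb R^n$ which dominates the Euclidean one is causal. Any $(X,g)$ becomes causal when $g$ is multiplied by a large enough conformal factor in a distant shell. So the condition allows arbitrary topology, trapping and conjugate points.

Once the phase is known, we use the following theorem of Belishev and Kurylev [2]; see [14] for the version with a potential.

**Theorem 1.1.** *Let $(N_j,g_j)$, $j=1,2$, be compact connected Riemannian manifolds whose non-empty boundaries are isometrically identified, and let $V_j$ be smooth and real. Suppose the Dirichlet to Neumann maps of $\Delta_{g_j}+V_j-z$ agree as meromorphic functions of $z$. Then there is an isometry $\Psi:N_1\to N_2$ fixing the boundary, with $V_1=V_2\circ\Psi$.*

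Our main result is

**Theorem 1.2.** *Let $P_1,P_2$ be perturbations with causal metrics and non-negative potentials. If $|f_1|=|f_2|$ on a non-empty open subset of $(0,\infty)\times\mathbb S^{n-1}\times\mathbb S^{n-1}$, then $P_1$ and $P_2$ are congruent. If $n=3$, only one of the metrics need be assumed causal.*

Causality can be replaced by genericity. Fix $X$ and $R>R_0$, and let $\mathcal G$ be the space of metrics on $X$ which are Euclidean for $|x|\ge R$. It is a Baire space in the $C^\infty$ topology.

**Theorem 1.3.** *For $g_1$ in a residual subset of $\mathcal G$ the following holds. Let $P_1=\Delta_{g_1}$, and let $P_2$ be any perturbation, on any manifold, with $V_2\ge0$. If $n\ge4$, assume that $\alpha_1\alpha_2\ge0$. If $|f_1|=|f_2|$ on a non-empty open set, then $P_1$ and $P_2$ are congruent.*

The perturbations in [13] consist of a metric and a potential of either sign. In that class the phase is really needed.

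**Theorem 1.4.** *There are a causal metric $g$ on $\mathbb R^n$ and real potentials $V_\pm\in C_c^\infty(\mathbb R^n)$ such that $\Delta_g+V_+$ and $\Delta_g+V_-$ have the same cross section at all energies and directions, but no isometry of $g$ carries $V_+$ to $V_-$.*

Earlier work on metrics uses the phase. Isozaki and Lassas [11] treat very general ends from the scattering matrix at all energies, and uniqueness for smooth metrics from the zero frequency Dirichlet to Neumann map has recently been announced in [22].

The problem without phase has a longer history for potentials; see Chapter X of [3] and Problem 1.2 of [20]. The idea of finding the phase from unitarity when the amplitude is small is due to Newton [19] and Martin [16]. See also [1] and [7], and [27] for non-central forces. Crichton [5] showed that unitarity at one energy need not suffice. The Newton–Martin condition requires a lower bound on $|f|$, whereas for a general metric the leading low energy term changes sign. Moreover, modulus and unitarity are both preserved when $f$ is multiplied by $e^{i(\chi(\lambda,\theta)-\chi(\lambda,\omega))}$, for any real $\chi$. More recent uniqueness theorems change the experiment. They use near field intensities [15], known background scatterers [20], [26], or superpositions of plane waves [25]. The lack of a general result for single plane waves is noted in [12].

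Our proof uses analyticity in the energy, so it does not cover the polynomially decaying tails of [13]. We do not know whether there are two non-isometric metrics with the same cross section.

## 2. The Phase at Low Energy

In this section we determine the phase up to conjugation by a multiplication operator. For kernels on the sphere, $k\circ k'$ denotes composition, $kk'$ the pointwise product, and $k^\dagger(\theta,\omega)=\overline{k(\omega,\theta)}$. Unitarity of (1.2) reads
$$f-f^\dagger=2i\kappa\lambda^{n-2}f^\dagger\circ f. \tag{2.1}$$

A kernel $f$, defined for small $\lambda>0$, is called *admissible* if it satisfies (2.1) and is a convergent power series in $\lambda$ and $\lambda\log\lambda$, uniformly in $(\theta,\omega)$, with coefficients which are polynomials in $(\theta,\omega)$. Consider also kernels
$$K(\theta,\omega)=\beta-\theta\cdot M\omega,$$
with $\beta$ real and $M$ a real symmetric matrix. We call $K$ *non-degenerate* if $\beta\ne0$ and either $M=0$ or $M^2+n\beta M\ne0$. The main result of the section is the following

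**Proposition 2.1.** *Let $f_1,f_2$ be admissible, with $|f_1|=|f_2|$. Suppose $f_j=\lambda^p(K+o(1))$ for $j=1,2$, where $p\ge0$ is an integer and $K$ is non-degenerate.*

*i) For small $\lambda>0$, every $k\ge1$ and all directions,*
$$f_1(\omega_1,\omega_2)f_1(\omega_2,\omega_3)\cdots f_1(\omega_k,\omega_1)=f_2(\omega_1,\omega_2)f_2(\omega_2,\omega_3)\cdots f_2(\omega_k,\omega_1), \tag{2.2}$$
$$f_1(\theta,\eta)f_1(\eta,\omega)f_2(\theta,\omega)=f_2(\theta,\eta)f_2(\eta,\omega)f_1(\theta,\omega). \tag{2.3}$$

*ii) If $f_2-f_1=\lambda^{p+1}(D+o(1))$, then $D=i(\chi(\theta)-\chi(\omega))K$ for a real polynomial $\chi$.*

We first check that amplitudes have the required form. If $v$ is a Lipschitz function on $X$, equal to $\omega\cdot x$ for $|x|\ge R$, put
$$E(v)=\int_{X_R}|\nabla v|^2\,d\mathrm{vol}-\operatorname{vol}B_R .$$
This does not change when $R$ is increased.

**Lemma 2.1.** *If $V\ge0$, the amplitude is admissible, and its series also represents it for small $\lambda\neq0$ with $\operatorname{Im}\lambda\ge0$. If $V\not\equiv0$, then $f=\beta+o(1)$ with a constant $\beta<0$. If $V\equiv0$, then*
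$$f=\lambda^2\left(\alpha-\theta\cdot M\omega+o(1)\right),\qquad \omega\cdot M\omega=\inf E(v), \tag{2.4}$$
*where $M$ is real and symmetric, and the infimum is over Lipschitz $v$ equal to $\omega\cdot x$ outside a compact set.*

*Proof.* We use a boundary integral equation, as in [18]. Let $\Sigma=\{|x|=R\}$, with bilinear pairing $\langle\cdot,\cdot\rangle$. Let $\Lambda$ and $\Lambda_0$ be the Dirichlet to Neumann maps of $P-\lambda^2$ on $X_R$ and of $\Delta-\lambda^2$ on $B_R$. They are symmetric, and holomorphic in $\lambda^2$ near $0$. Put $\Gamma=\Lambda-\Lambda_0$, and let $G:H^{-1/2}(\Sigma)\to H^{1/2}(\Sigma)$ be the outgoing single layer operator.

Replace $\psi_\omega$ inside $\Sigma$ by the free solution with the same trace. The normal derivative then jumps by $\Gamma\psi_\omega$, so $(I+G\Gamma)\psi_\omega=e^{i\lambda\omega\cdot x}$ on $\Sigma$. By (1.1),
$$f=-\langle e^{-i\lambda\theta\cdot x},Ne^{i\lambda\omega\cdot x}\rangle,\qquad N=\Gamma(I+G\Gamma)^{-1}, \tag{2.5}$$
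provided the inverse exists.

The cut-off free resolvent has the form $R^0(\lambda)+\lambda^{n-2}\log\lambda\,R^1(\lambda)$, with $R^0,R^1$ entire. So $G$ is a holomorphic function of the two variables $\lambda$ and $\lambda\log\lambda$. At $\lambda=0$ we have $G^{-1}=\Lambda_0+\Lambda_e$, where the exterior map $\Lambda_e$ multiplies spherical harmonics of degree $l$ by $(l+n-2)/R$. There $I+G\Gamma=G(\Lambda+\Lambda_e)$, which is invertible since $\Lambda\ge0$. Hence $N$ is holomorphic in the two variables near the origin. Expanding the exponentials in (2.5) shows that $f$ is admissible.

At $\lambda=0$, and for $\ell=1$ or $\ell=\omega\cdot x$, consider on real $h\in H^{1/2}(\Sigma)$ the functional
$$\mathcal E(h)=\langle h,\Lambda h\rangle+\langle h-\ell,\Lambda_e(h-\ell)\rangle-\langle 2h-\ell,\Lambda_0\ell\rangle .$$
It is minimized by $h_0=(I+G\Gamma)^{-1}\ell$, and
$$\min\mathcal E=\langle\ell-h_0,G^{-1}\ell\rangle=\langle\ell,N\ell\rangle .$$
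For $\ell=1$ the last term of $\mathcal E$ is absent. The minimum is then positive unless $\langle1,\Lambda1\rangle=0$, which forces $V\equiv0$. This proves the claim for $V\not\equiv0$.

Let $V\equiv0$. Then $\Gamma1=O(\lambda^2)$, and the divergence theorem gives $\langle1,\Gamma1\rangle=-\alpha\lambda^2+O(\lambda^4)$. The operator $N=\Gamma-\Gamma(I+G\Gamma)^{-1}G\Gamma$ is symmetric, and by this formula it has the same two properties. So (2.5) gives the expansion in (2.4), with $\theta\cdot M\omega=\langle\theta\cdot x,N(0)\,\omega\cdot x\rangle$. For $\ell=\omega\cdot x$ and smooth $h$, Green's formula and Dirichlet's principle show that $\mathcal E(h)$ is the infimum of $E(v)$ over those $v$ with trace $h$. This gives the formula for $M$. $\square$

Polynomials on the sphere are the restrictions of regular functions on the smooth irreducible quadric $Q=\{\zeta\in\mathbb C^n:\zeta\cdot\zeta=1\}$. We also use the cone $C=\{\zeta\cdot\zeta=0\}$. It is irreducible because $n\ge3$, and no non-zero homogeneous harmonic polynomial vanishes identically on it.

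**Lemma 2.2.** *Let $K$ be non-degenerate, and let $W$ be a real antisymmetric polynomial kernel such that*
$$W\,(K\circ K)=K\,(K\circ W+W\circ K). \tag{2.6}$$
*Then $W=(\chi(\theta)-\chi(\omega))K$ for a real polynomial $\chi$.*

*Proof.* We first show that $K$ divides $W$. This is clear if $M=0$. Otherwise
$$K\circ K=\beta^2+\tfrac1n\,\theta\cdot M^2\omega=\beta K+\theta\cdot M'\omega,\qquad M'=\beta M+\tfrac1nM^2\ne0 .$$
By (2.6), $K$ divides $(\theta\cdot M'\omega)W$. So $W/K$ is regular on $Q\times Q$ away from
$$Z=\{K=0,\ \theta\cdot M'\omega=0\}.$$

Since $K(\theta,\omega)+K(-\theta,\omega)=2\beta\neq0$, the function $K(\cdot,\omega)$ cannot vanish identically on a non-empty set which is invariant under $\theta\mapsto-\theta$. In particular each fibre $Z_\omega\subset Q$ has dimension at most $n-2$. For $\omega$ outside a proper subvariety, $v=M'\omega$ satisfies $v\cdot v\ne0$. Then $Q\cap v^\perp$ is an irreducible invariant quadric of dimension $n-2$, so $\dim Z_\omega\le n-3$. Hence $Z$ has codimension at least two, and $\phi=W/K$ is a polynomial. It is real and antisymmetric, and
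$$\phi\,(K\circ K)=K\circ W+W\circ K. \tag{2.7}$$

Now decompose kernels into components of bidegree $(i,j)$, that is, spherical harmonics of degree $i$ in $\theta$ and $j$ in $\omega$. The product of non-zero components of bidegrees $(i,j)$ and $(i',j')$ has only components of bidegree at most $(i+i',j+j')$ in each entry. Its top component is non-zero. Indeed, after homogeneous extension it agrees with the product on $C\times C$, which is irreducible.

Put $e=0$ if $M=0$, and $e=1$ otherwise. Then $K\circ K$ has bidegree at most $(e,e)$, and its $(e,e)$ component is non-zero. The right side of (2.7) has no component with both degrees greater than $e$. Suppose $\phi$ has a non-zero component with $i,j\ge1$, and choose one with $i+j$ maximal. Then the $(i+e,j+e)$ component of the left side is non-zero, a contradiction. So $\phi=\chi(\theta)+\chi'(\omega)$, and antisymmetry gives $\chi'=-\chi$. $\square$

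*Proof of Proposition 2.1.* We work in the larger class of kernels which satisfy (2.1) and have an asymptotic expansion in monomials $\lambda^j(\log\lambda)^l$, $j,l\ge0$. We require finitely many terms for each $j$, and polynomial coefficients. Let $f_1,f_2$ be in this class and satisfy the other hypotheses. Suppose
$$f_2-f_1=\lambda^p\delta\,(D+o(1)),\qquad \delta=\lambda^j(\log\lambda)^l,\quad j\ge1 .$$

Write $f_m=A_m+iH_m$ with $A_m,H_m$ Hermitian, and put $\varepsilon=\kappa\lambda^{n-2}$. By (2.1),
$$H_m=\varepsilon\lambda^{2p}(K\circ K+o(1)),\qquad H_2-H_1=\varepsilon\lambda^{2p}\delta\,(K\circ D+D^\dagger\circ K+o(1)).$$
Since $\varepsilon\lambda^p\to0$, it follows that $D=D^\dagger$ and $A_2-A_1=\lambda^p\delta(D+o(1))$.

Pointwise we have
$$|f_m|^2=\left(|A_m|^2+|H_m|^2\right)+2\operatorname{Im}(A_m\overline{H_m}).$$
The first term is symmetric in $(\theta,\omega)$ and the second is antisymmetric, so each is independent of $m$. The first gives $K\operatorname{Re}D=0$ at order $\lambda^{2p}\delta$. Thus $D=iW$ with $W$ real and antisymmetric. The second gives
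$$\begin{aligned}0&=\operatorname{Im}\left((A_2-A_1)\overline{H_2}+A_1\overline{(H_2-H_1)}\right)\\&=\varepsilon\lambda^{3p}\delta\left(W(K\circ K)-K(K\circ W+W\circ K)+o(1)\right).\end{aligned}$$
By Lemma 2.2, $D=i(\chi(\theta)-\chi(\omega))K$. Taking $\delta=\lambda$ proves ii).

Now replace $f_1$ by $e^{i\delta(\chi(\theta)-\chi(\omega))}f_1$. This preserves the class, the modulus and the leading term, and makes $f_2-f_1=o(\lambda^p\delta)$. Each repetition either lowers $l$ or raises $j$. So for every $J$ there is a function $u(\lambda,\omega)$ of modulus one such that the original kernels satisfy
$$f_2(\theta,\omega)=u(\theta)f_1(\theta,\omega)u(\omega)^{-1}+O(\lambda^J).$$
Therefore (2.2) and (2.3) hold up to $O(\lambda^\infty)$. Both sides are convergent series in $\lambda$ and $\lambda\log\lambda$. Such a series can be $O(\lambda^\infty)$ only if it is zero, since otherwise its terms of lowest total degree dominate the rest. This proves i). $\square$

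## 3. Proof of the Theorems

Until the proof of Theorem 1.4 all potentials are non-negative. We use the following standard facts; see [6], [17] and [24]. The amplitude is holomorphic in $\lambda$ near $\{\operatorname{Im}\lambda\ge0\}\setminus\{0\}$, and in $\theta,\omega\in Q$. For real directions,
$$f(-\bar\lambda,\theta,\omega)=\overline{f(\lambda,\theta,\omega)},\qquad f(\lambda,\theta,\omega)=f(\lambda,-\omega,-\theta).$$
If $f(\lambda,\cdot,\omega)\equiv0$, then $\psi_\omega=e^{i\lambda\omega\cdot x}$ on the Euclidean end, by Rellich's lemma. Since $|f|^2$ is real analytic, equality of two cross sections on an open set implies their equality for all real $\lambda\ne0$ and all directions.

For $\operatorname{Im}\lambda>0$, and a cut-off $\chi_0$ supported in the end and equal to one near infinity,
$$\psi_\omega=\chi_0e^{i\lambda\omega\cdot x}-(P-\lambda^2)^{-1}[P,\chi_0]e^{i\lambda\omega\cdot x}.$$
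The resolvent has norm at most $(\operatorname{Im}\lambda)^{-2}$. With local elliptic estimates this gives
$$|f(\lambda,\theta,\omega)|\le Ce^{C|\lambda|(|\theta|+|\omega|)}\left(1+(\operatorname{Im}\lambda)^{-2}\right),\qquad\theta,\omega\in Q. \tag{3.1}$$

Call $\omega\in\mathbb S^{n-1}$ *visible* if neither $f(\lambda,\cdot,\omega)$ nor $f(\lambda,\cdot,-\omega)$ vanishes identically for any $\lambda$ with $\operatorname{Im}\lambda>0$. Theorems 1.2 and 1.3 will be deduced from the following

**Proposition 3.1.** *Let $P_1,P_2$ have the same cross section and the same non-degenerate leading term $\lambda^pK$. If the visible directions of $P_1$ are dense, then $P_1$ and $P_2$ are congruent.*

We need two lemmas.

**Lemma 3.1.** *If $f_2=e^{i\lambda a\cdot(\omega-\theta)}f_1$ for some $a\in\mathbb R^n$, then $P_1$ and $P_2$ are congruent.*

*Proof.* After translating the coordinates on the end of $X_1$, we have $f_1=f_2$. Take $R$ large. For small $\lambda>0$ the plane waves span a dense subspace of $H^{1/2}(\Sigma)$. So (2.5) determines $N$, and hence $\Gamma=N(I-GN)^{-1}$. The Dirichlet to Neumann maps thus agree for small $\lambda>0$, and by continuation for all $\lambda$. Theorem 1.1 gives an isometry of the compact parts which fixes $\Sigma$. It is the identity near $\Sigma$, where both metrics are Euclidean, and we extend it by the identity. $\square$

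**Lemma 3.2.** *Let $u_1,u_2\not\equiv0$ be holomorphic for $\operatorname{Im}\lambda>0$ and bounded by $Ce^{C|\lambda|}(1+(\operatorname{Im}\lambda)^{-2})$. Suppose $u_2=e^{ih}u_1$, where $h$ is entire and real on $\mathbb R$. Then $h$ is affine.*

*Proof.* Put $\lambda=i(1+z)/(1-z)$. For $\frac12\le r<1$, the mean of $\log^+|u_j|$ over $|z|=r$ is at most $C\log\frac2{1-r}$. The mean of $\log|u_j|$ increases with $r$. So the same bound holds for the mean of $\big|\log|u_j|\big|$, and hence for that of $|\operatorname{Im}h|$.

The Schwarz integral formula gives $|h|\le C(1-|z|)^{-3/2}$. Since $1-|z|^2=4\operatorname{Im}\lambda/|\lambda+i|^2$, we obtain by reflection
$$|h(\lambda)|\le C(1+|\lambda|)^3|\operatorname{Im}\lambda|^{-3/2},\qquad\lambda\notin\mathbb R .$$
Averaging the subharmonic function $\log|h|$ over unit circles shows that $|h|\le C(1+|\lambda|)^3$. Thus $h$ is a polynomial. It is $O(|\lambda|^{3/2})$ on the imaginary axis, so its degree is at most one. $\square$

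*Proof of Proposition 3.1.* By Proposition 2.1 and analytic continuation, (2.2) and (2.3) hold for $\operatorname{Im}\lambda>0$. Fix directions $\theta,\omega$, visible for $P_1$, with $K(\theta,\omega)\ne0$. Such pairs are dense. As in one-dimensional phase retrieval, compare [15], we study the zeros and poles of
$$\rho(\lambda)=f_2(\lambda,\theta,\omega)/f_1(\lambda,\theta,\omega).$$

Let $\operatorname{Im}\lambda_0>0$. By visibility, reciprocity and analyticity, there is an $\eta$ such that $f_1(\theta,\eta)$, $f_1(\eta,\theta)$, $f_1(\eta,\omega)$ and $f_1(\omega,\eta)$ are all non-zero at $\lambda_0$. By (2.2) with $k=2$, the same is true of $f_2$. Then (2.3) shows that $\rho$ is holomorphic and non-zero at $\lambda_0$.

On $\mathbb R\setminus\{0\}$ we have $|\rho|=1$, so there are no zeros or poles there either. By Lemma 2.1, $\rho\to1$ as $\lambda\to0$ in the closed half-plane. Hence $\rho=e^{ih}$, where $h$ is continuous on the closed half-plane, real on $\mathbb R$, and zero at $0$. By reflection $h$ is entire. Lemma 3.2 and (3.1) give
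$$f_2(\lambda,\theta,\omega)=e^{i\lambda\tau(\theta,\omega)}f_1(\lambda,\theta,\omega).$$

Thus $f_2-f_1=\lambda^{p+1}(i\tau K+o(1))$ on a dense set of pairs. The coefficients of all larger monomials in the series of $f_2-f_1$ therefore vanish identically. By Proposition 2.1 ii), $\tau=\chi(\theta)-\chi(\omega)$ for a real polynomial $\chi$. By continuity and analyticity,
$$f_2=e^{i\lambda(\chi(\theta)-\chi(\omega))}f_1,\qquad\theta,\omega\in Q. \tag{3.4}$$

Write $\chi$ as a sum of homogeneous harmonic polynomials, and suppose that the top one, $\chi_d$, has degree $d\ge2$. Choose $\zeta\in C$ with $\chi_d(\zeta)\ne0$, and a real unit vector $\theta_0$ orthogonal to $\operatorname{Re}\zeta$ and $\operatorname{Im}\zeta$. The line $\theta_0+t\zeta$ lies in $Q$, and on it $\chi$ has degree $d$ in $t$. Choose a real $\omega$ with $K(\theta_0,\omega)\ne0$, and then $\lambda$ with $\operatorname{Im}\lambda>0$ and $f_1(\lambda,\theta_0,\omega)\ne0$.

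By (3.1), both functions $f_j(\lambda,\theta_0+t\zeta,\omega)$ are entire in $t$ of order at most one, and they are not identically zero. By (3.4) their quotient is entire of order $d$, which contradicts Hadamard's factorization theorem. So $\chi$ is affine, and Lemma 3.1 applies. $\square$

Next we verify the hypotheses for causal metrics. The lower bound for $M$ below adapts the Besicovitch–Gromov filling argument [10]. The visibility argument is a form of the classical link between causality and positivity of the forward amplitude [21].

**Lemma 3.3.** *Let $g$ be causal and $V\ge0$. Then $\alpha\ge0$. Moreover, either $f\equiv0$, or the leading term of $f$ is non-degenerate and the visible directions are dense.*

*Proof.* By causality, $\omega\cdot x$ is $1$-Lipschitz for $d_g$ on $|x|\ge R$. Extend it to a $1$-Lipschitz function $\varphi_\omega$ on $X$. Let $M$ be the matrix in (2.4) for the metric $g$. Then
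$$\omega\cdot M\omega\le E(\varphi_\omega)\le\alpha .$$

Complete $\omega$ to an orthonormal basis $\omega,e_2,\dots,e_n$. Let $v$ be a competitor in (2.4), and enlarge $R$ so that $v=\omega\cdot x$ for $|x|\ge R$. In this basis, the Lipschitz map $(v,\varphi_{e_2},\dots,\varphi_{e_n}):X_R\to\mathbb R^n$ is the identity on the boundary. Its image contains $B_R$, since a compact manifold does not retract onto its boundary. Its Jacobian is at most $|\nabla v|$ in absolute value. By the area formula,
$$\operatorname{vol}B_R\le\int_{X_R}|\nabla v|\le\tfrac12\int_{X_R}(|\nabla v|^2+1)=\operatorname{vol}B_R+\tfrac12(E(v)+\alpha).$$
We conclude that
$$-\alpha I\le M\le\alpha I. \tag{3.5}$$
In particular $\alpha\ge0$.

Suppose $V\equiv0$ and $M=\alpha I$. Then every $\varphi_\omega$ minimizes $E$, so it is harmonic, and $|\nabla\varphi_\omega|=1$. By the maximum principle $\varphi_\omega$ is linear in $\omega$. So these functions are the components of a local isometry $X\to\mathbb R^n$ which is the identity at infinity. By completeness it is an isometry, and $f\equiv0$. We exclude this case from now on.

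If $V\not\equiv0$, the leading term is a non-zero constant, which is non-degenerate. If $V\equiv0$, then (3.5) and $M\ne\alpha I$ give $\alpha>0$. By (3.5), $M+n\alpha I$ is invertible, so the leading term is again non-degenerate.

Finally, suppose $f(\lambda,\cdot,\omega)\equiv0$ with $\operatorname{Im}\lambda>0$. Put $\varphi=\varphi_\omega$ and $\psi_\omega=e^{i\lambda\varphi}w$. Then $w$ is Lipschitz and equal to $1$ for $|x|\ge R$. Multiply $(P-\lambda^2)\psi_\omega=0$ by $e^{-i\lambda\varphi}\bar w$ and integrate by parts over $X_R$. The boundary term is a multiple of $\int_\Sigma\omega\cdot x\,dS=0$. We obtain $c_0+c_1\lambda-c_2\lambda^2=0$, where
$$c_0=\int\left(|\nabla w|^2+V|w|^2\right),\qquad c_1=2\int\nabla\varphi\cdot\operatorname{Im}(\bar w\nabla w),\qquad c_2=\int(1-|\nabla\varphi|^2)|w|^2 .$$
Here $c_1$ is real and $c_0,c_2\ge0$. Dividing by $\lambda$ and taking imaginary parts gives $c_0=c_2=0$.

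Thus $w\equiv1$, $V\equiv0$ and $|\nabla\varphi|=1$. The equation for $e^{i\lambda\varphi}$ now shows that $\varphi$ is smooth and harmonic. So it minimizes $E$, and $\omega\cdot M\omega=\alpha$. By (3.5), $\omega$ lies in the proper subspace $\ker(\alpha I-M)$. Every direction outside this subspace is therefore visible. $\square$

**Lemma 3.4.** *For $V\equiv0$ and $g$ in a residual subset of $\mathcal G$, the kernel $\alpha-\theta\cdot M\omega$ is non-degenerate and the visible directions are dense.*

*Proof.* If $M\ne0$ and $M^2+n\alpha M=0$, then $\operatorname{tr}M=-nk\alpha$ for some $k\in\{1,\dots,n\}$. So the kernel is non-degenerate on the open set where none of the numbers $\alpha$ and $\operatorname{tr}M+nk\alpha$ vanishes. Let $u\ge0$ be a non-zero smooth function supported in the interior of $X_R$. Along the path $e^{2su}g$, $\alpha$ increases strictly, and by (2.4) $\operatorname{tr}M$ does not decrease. So this open set is dense.

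Fix $\omega$ and a compact set $L\subset\{\operatorname{Im}\lambda>0\}$. Call $(g,\lambda)$ *bad* if $f(\lambda,\cdot,\omega)\equiv0$. The metrics with no bad $\lambda\in L$ form an open set. It suffices to show that this set is dense, since we may then intersect over countably many $\omega$ and $L$. By approximation, we may start from a metric $g$ which is also Euclidean on a shell $R-\epsilon<|x|<R$.

Let $(g,\lambda)$ be bad, so that $\psi_\omega=e^{i\lambda\omega\cdot x}$ on the shell. Let $\dot g$ be a real trace-free variation supported in the shell. By Green's formula,
$$\dot f(\lambda,\theta,\omega)=\int\dot g(\nabla\psi_\omega,\nabla\psi_{-\theta})\,dx=i\lambda\int e^{i\lambda\omega\cdot x}(\dot g\,\omega)\cdot\nabla\psi_{-\theta}\,dx .$$
Here $\dot g\,\omega$ is an arbitrary real vector field with compact support in the shell.

We claim that $\dot g\mapsto\dot f(\lambda,\cdot,\omega)$ has real rank at least three. Otherwise, for three distinct directions $\theta_k$, some non-trivial combination $\sum c_k\psi_{-\theta_k}$ has zero gradient on the shell. It solves the Helmholtz equation with $\lambda\ne0$, so it vanishes on the shell, and hence on the whole end. Then $\sum c_ke^{-i\lambda\theta_k\cdot x}$ is a non-zero $L^2$ eigenfunction of the Euclidean Laplacian, which is impossible.

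By compactness there is a family $g_s=g+\sum_{k=1}^ms_k\dot g_k$ whose $s$-derivative already has rank at least three at every bad pair $(g,\lambda)$ with $\lambda\in L$. Near $\{0\}\times L$, the bad pairs $(s,\lambda)\in\mathbb R^m\times\mathbb C$ then lie in finitely many submanifolds of dimension $m-1$. Their projection to $\mathbb R^m$ has measure zero. So there are arbitrarily small $s$ for which $g_s$ has no bad $\lambda\in L$. $\square$

The modulus fixes the leading term only up to sign. In dimension three the sign is settled by the second heat coefficient, which Sá Barreto and Tang [23] used in a similar way to produce resonances.

**Lemma 3.5.** *Let $n=3$, $V_1\equiv V_2\equiv0$ and $|f_1|=|f_2|$, and let $\lambda^2K_j$ be the terms in (2.4). If $K_1$ is non-degenerate, then $K_2\ne-K_1$.*

*Proof.* Suppose $K_2=-K_1$. The kernel $-\overline{f_2}$ corresponds in (1.2) to the complex conjugate of $S_2$. So it is admissible, with leading term $\lambda^2K_1$. Apply (2.2) to $f_1$ and $-\overline{f_2}$, continue analytically to all $\lambda>0$, and integrate over the directions. All powers of the two operators have equal traces, so $\det S_1=\overline{\det S_2}$.

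Consider the relative heat traces
$$Z_j(t)=\lim_{R\to\infty}\left(\int_{X_{j,R}}e^{-t\Delta_{g_j}}(x,x)\,d\mathrm{vol}-(4\pi t)^{-3/2}\operatorname{vol}B_R\right).$$
There are no eigenvalues. So by the Birman–Krein formula [4], $Z_j(t)$ is, up to an additive constant, a fixed multiple of $\int_0^\infty e^{-t\lambda^2}\partial_\lambda\log\det S_j\,d\lambda$. Hence $Z_1+Z_2$ is constant.

As $t\to0$, the coefficient of $t^{1/2}$ in $Z_j$ is, by [8],
$$\frac{(4\pi)^{-3/2}}{120}\int_{X_j}\left(\mathrm{Scal}^2+2|\mathrm{Ric}|^2\right)d\mathrm{vol}.$$
These two non-negative numbers add up to zero, so $g_1$ is flat. Since $X_1$ has a Euclidean end, it is $\mathbb R^3$, by the equality case of the Bishop–Gromov inequality. Then $\alpha_1=0$, contrary to non-degeneracy. $\square$

*Proof of Theorems 1.2 and 1.3.* Let $g_1$ be causal, or in the residual set of Lemma 3.4, respectively. If $f_1\equiv0$, then $f_2\equiv0$ and Lemma 3.1 applies. Otherwise, by Lemma 3.3 or Lemma 3.4, $P_1$ has a non-degenerate leading term and a dense set of visible directions. By Proposition 3.1 it remains to show that the leading terms agree.

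By Lemma 2.1, $V_1\equiv0$ if and only if $V_2\equiv0$. If the potentials are non-zero, the leading terms are negative constants of the same modulus, so they agree. If the potentials vanish, then $K_1^2=K_2^2$, so $K_2=\pm K_1$. The minus sign would give $\alpha_2=-\alpha_1\ne0$. This is excluded by Lemma 3.3 when both metrics are causal, by hypothesis in Theorem 1.3 when $n\ge4$, and by Lemma 3.5 when $n=3$. $\square$

To obtain Theorem 1.4 we arrange that almost no direction is visible, and reflect the resulting zeros of the amplitude in the real axis. The device is related to the Darboux transformation, and to the links between different conductivity problems in [9].

*Proof of Theorem 1.4.* Let $b\in C_c^\infty(\mathbb R^n)$ satisfy $-1<b\le0$. Put $B_\pm=\partial_1\pm1$ and
$$L_\pm=\Delta+B_\pm^*\,b\,B_\pm=-\operatorname{div}(\sigma\nabla\,\cdot\,)+b\mp\partial_1b,\qquad\sigma=\operatorname{diag}(1+b,1,\dots,1).$$
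The metric $g=\sigma^{-1}$ dominates the Euclidean one, so it is causal. With $m=(1+b)^{-1/4}$ we have
$$m^{-1}L_\pm m=\Delta_g+V_\pm,\qquad V_\pm=b\mp\partial_1b-m^{-1}\operatorname{div}(\sigma\nabla m).$$
Since $m=1$ near infinity, $\Delta_g+V_\pm$ has the same amplitude $f_\pm$ as $L_\pm$.

Fix $\lambda>0$, and let $\mathcal R$ be the free outgoing resolvent. Put $\gamma_\pm(\omega)=i\lambda\omega_1\pm1$ and $u=\gamma_-/\gamma_+$, so that $|u|=1$. Let $\psi_+$ be the scattering solution for $L_+$, and put $h=bB_+\psi_+$. Then $\psi_+=e^{i\lambda\omega\cdot x}-\mathcal RB_+^*h$. Define
$$\psi_-=e^{i\lambda\omega\cdot x}-u(\omega)\,\mathcal RB_-^*h .$$
The operator $\mathcal R$ commutes with $\partial_1$, and $B_+B_+^*=B_-B_-^*=1-\partial_1^2$. Hence $B_-\psi_-=u(\omega)B_+\psi_+$, and so $bB_-\psi_-=u(\omega)h$. It follows that $\psi_-$ is the scattering solution for $L_-$. By (1.1) and Green's formula,
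$$f_+=-\overline{\gamma_+(\theta)}\,\hat h(\lambda\theta),\qquad f_-=-u(\omega)\,\overline{\gamma_-(\theta)}\,\hat h(\lambda\theta).$$
Therefore $|f_+|=|f_-|$.

Now let the support of $b$ be a union of $n+1$ disjoint closed balls, with distinct radii and affinely independent centres, and let $b$ be real analytic inside each ball. The scalar curvature of $g$ is $-2m^{-2}\sum_{j\ge2}\partial_j^2(m^2)$. By the maximum principle it does not vanish identically in any of the balls, so its support is that of $b$.

An isometry of $g$ preserves this support, and is a rigid motion on its connected Euclidean complement. The rigid motion fixes the $n+1$ centres, so it is the identity, and hence so is the isometry. Since $V_+-V_-=-2\partial_1b\not\equiv0$, the theorem follows. $\square$
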